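\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ku}{\mathcal{K}u}
\newcommand{\Db}{\mathrm{D}^b}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
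\newcommand{\spe}{\mathrm{sp}}
\newcommand{\ch}{\mathrm{ch}}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Bl}{Bl}

\title[Kuznetsov components without good reduction]{Kuznetsov components of Fano threefolds without good reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Torelli theorems compare the Kuznetsov component of a Fano threefold with its intermediate Jacobian. We show that these two invariants do not degenerate together. There are thirteen families of smooth Fano threefolds whose general member is neither rational nor birational to a cubic. In each of them we construct a degeneration along which the intermediate Jacobian has a smooth limit, while the Kuznetsov component has no smooth and proper limit of geometric origin, even after base change and even as a subcategory of a larger family. Thus the categorical N\'eron--Ogg--Shafarevich criterion fails. The obstruction is a half-integral intersection number. It also shows that, for a very general member of these families, the Kuznetsov component does not embed in any category glued from powers of the intermediate Jacobian, and there is no universal codimension two cycle.
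\end{abstract}

\maketitle

\section{Introduction}

A smooth Fano threefold $X$ has two basic linear invariants. One is its intermediate Jacobian $J(X)$. The other is its Kuznetsov component $\Ku(X)$, the orthogonal of an exceptional collection in $\Db(X)$. Perry recovered the first from the second \cite{Per22}, so the period map factors as
\[
X\longmapsto \Ku(X)\longmapsto J(X).
\]
Jacovskis, Lin, Liu and Zhang \cite{JLLZ23} described the differentials of both arrows through Hochschild cohomology. They proved that the differential of the second arrow is injective in many cases, including ordinary Gushel--Mukai threefolds. They also explained that a conjecture of Debarre, Iliev and Manivel \cite{DIM12} amounts to the generic injectivity of this arrow for those threefolds. This suggests that a moduli space of Kuznetsov components should look like a subvariety of the moduli space of principally polarized abelian varieties.

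The global question is then whether the second arrow is proper, once all smooth and proper limits of categories are admitted. If the varieties $J(X_t)$ converge to an abelian variety, do the categories $\Ku(X_t)$ converge to a smooth and proper category? A positive answer would be a categorical N\'eron--Ogg--Shafarevich criterion.

There is evidence in its favour. Kuznetsov and Shinder \cite{KS23} constructed such limits along certain nodal degenerations of prime Fano threefolds. Alexeev and Kuznetsov \cite{AK25} did so, after adjoining an exceptional object, for curves degenerating to two components meeting in a point. In both cases the varieties become singular, while the Jacobians and the categories stay smooth. We refer to \cite{Kuz21} for a survey of this circle of ideas.

\subsection{Main results}

\subsubsection{Degenerations of Kuznetsov components}

Let $R$ be the local ring of a smooth complex curve at a point, and let $K$ be its fraction field. We say that a $K$-linear category has \emph{potentially good reduction} if, after a finite extension, it embeds fully faithfully in the generic fibre of a smooth and proper $R$-linear category of geometric origin. The last condition allows subcategories of perfect complexes on arbitrarily singular projective $R$-schemes, and of gluings of these (Definition~\ref{def:good}).

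Of the $105$ families of smooth Fano threefolds, the following thirteen have a general member which is neither rational nor birational to a cubic threefold (see \cite{IP99,HT19}):
\begin{equation}\label{eq:list}
X_2,\ X_4,\ X_6,\ X_8,\ X_{10},\qquad Y_1,\ Y_2,\qquad
\text{2-1},\ \text{2-2},\ \text{2-3},\ \text{2-6},\ \text{2-8},\ \text{3-1}.
\end{equation}
Here $X_d$ and $Y_d$ are the families of Picard rank one and degree $d$, of index one and two respectively. The others carry their Mori--Mukai numbers.

\begin{theorem}[Theorem~\ref{thm:fano}]\label{intro:main}
Each family in \eqref{eq:list} has a member $X$ over such a field $K$ with the following properties.
\begin{enumerate}
\item The intermediate Jacobian $J(X)$ has good reduction.
\item The Kuznetsov component $\Ku(X)$ does not have potentially good reduction, whichever exceptional collection is used to define it.
\item Over $\overline K$, the threefold $X$ is not stably birational to any smooth projective variety with potentially good reduction.
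\end{enumerate}
\end{theorem}

The examples are simple. For quartic double solids one can take
\begin{equation}\label{eq:example}
w^2=q_1q_2+t^2q_3q_4,
\end{equation}
where the $q_i$ are very general quadrics on $\PP^3$. The monodromy is trivial, and the special fibre is a rational Fano threefold with quotient singularities.

\subsubsection{Very general Fano threefolds}

By Theorem~\ref{intro:main}, no construction of $\Ku(X)$ from $J(X)$ can make sense, smoothly and geometrically, for all principally polarized abelian varieties. This has consequences for a single complex threefold.

\begin{theorem}[Theorem~\ref{thm:general}]\label{intro:general}
Let $X$ be a very general complex member of a family in \eqref{eq:list}.
\begin{enumerate}
\item There is no fully faithful functor from $\Ku(X)$ to a proper category of the form $\langle \Db(A_1),\dots,\Db(A_l)\rangle$, where each $A_i$ is a point or is isogenous to a power of $J(X)$.
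\item There is no universal codimension two cycle on $J(X)\times X$.
\end{enumerate}
\end{theorem}

A cycle in $\CH^2(J(X)\times X)$ is \emph{universal} if its Abel--Jacobi map $J(X)\to J(X)$ is the identity. Voisin \cite{Voi15} gave the first rationally connected threefolds without one, namely resolutions of very general quartic double solids with seven nodes. She also showed that stably rational threefolds have one. So part (2) gives a single short proof of the stable irrationality of all thirteen families, which is due to Voisin \cite{Voi15}, Colliot-Th\'el\`ene--Pirutka \cite{CTP16}, Beauville \cite{Bea16} and Hassett--Tschinkel \cite{HT19}.

\subsubsection{The method and its limits}

A smooth and proper limit of $\Ku(X)$ forces the middle part of the diagonal to extend, as a class of perfect complexes, over any regular model. We deduce that the limit Hodge structure on $H_3(X,\Z)$ is a direct summand of the homology of a semistable special fibre. This is always true over $\Q$ when the monodromy is trivial. It can fail over $\Z$ when $X$ acquires a curve of nodes of positive genus, because a splitting then produces two integral classes with intersection number in $\frac12+\Z$.

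Extending a cycle over a degeneration in order to obstruct it is the idea of Voisin's specialization method \cite{Voi15}. The closest form of that method is due to Pavic and Schreieder \cite{PS23}, who compare one-cycles on the components of a semistable fibre with zero-cycles on their intersections. Our obstruction is a Hodge-theoretic relative of theirs.

We leave two questions open. We prove nothing about the four families birational to cubic threefolds. We also do not exclude limits given by abstract smooth and proper dg algebras which are not of geometric origin.

\subsection{Organization of the paper}
Section~\ref{sec:categories} defines good reduction and derives from it an extension of the diagonal. Section~\ref{sec:hodge} turns this into a condition on Hodge structures, and shows that the condition fails for degenerations along a curve of nodes. Section~\ref{sec:fano} constructs such degenerations of Fano threefolds and proves the two theorems above.

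\section{Good reduction of categories}\label{sec:categories}

We work over $\C$. Throughout, $R=\cO_{B,o}$ is the local ring of a smooth pointed curve, $K$ is its fraction field, and $t$ is a uniformizer. An \emph{extension} of $R$ is one induced by a nonconstant morphism of smooth pointed curves. Objects over $R$ or $K$ are spread out over a neighbourhood, or a punctured neighbourhood, of $o$. A subscript $s$ denotes the fibre at a nearby point other than $o$.

Categories are idempotent complete pretriangulated dg categories, and functors are dg quasi-functors.

\subsection{Definitions}

An $R$-linear category $\cB$ is \emph{proper} if its complexes of morphisms are perfect over $R$. It is \emph{smooth} if its diagonal bimodule $\Delta_\cB$ is perfect, that is, belongs to $\cB^{\op}\otimes_R\cB$.

\begin{definition}\label{def:good}
An $R$-linear category $\cB$ is \emph{of geometric origin} if it is a full subcategory of a proper $R$-linear category with an $R$-linear semiorthogonal decomposition
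\[
\cT=\langle \Perf(\cY_1),\dots,\Perf(\cY_l)\rangle,
\]
where the $\cY_i$ are flat projective $R$-schemes. A $K$-linear category has \emph{potentially good reduction} if, after an extension, it has a fully faithful $K$-linear functor to $\cB_K$, for some smooth and proper $R$-linear category $\cB$ of geometric origin.
\end{definition}

\begin{example}
Every semiorthogonal component of a smooth projective family is of geometric origin. So are the families of \cite{KS23}, which lie in the derived category of a regular total space. The definition also allows one to glue on exceptional objects, as in \cite{AK25}.
\end{example}

For a smooth projective threefold $X$, we write $\Ku(X)$ for the first component of any decomposition $\Db(X)=\langle\Ku(X),E_1,\dots,E_n\rangle$ with exceptional objects $E_i$. The case $n=0$ is allowed.

\subsection{Extending the diagonal}

A \emph{model} of a smooth projective threefold $X$ over $K$ is a flat projective $R$-scheme with generic fibre $X$. We write $K_0$ for the Grothendieck group of perfect complexes.

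\begin{definition}
Let $\cX$ be a model of $X$. A class $\cP\in K_0(\cX\times_R\cX)$ \emph{extends the middle diagonal} if $\ch_3(\cP_s)$ and the class of the diagonal have the same K\"unneth component in $H^3(X_s,\Q)\otimes H^3(X_s,\Q)$.
\end{definition}

\begin{proposition}\label{prop:diagonal}
Suppose that $\Ku(X)$ embeds fully faithfully in $\cB_K$, where $\cB$ is smooth and proper over $R$ and of geometric origin. Then every regular model $\cX$ of $X$ carries a class which extends the middle diagonal.
\end{proposition}

\begin{proof}
Let $i\colon\Ku(X)\to\Db(X)$ be the inclusion, let $i^!$ be its right adjoint, and let $P$ be the kernel of $ii^!$. The orthogonal of $\Ku(X)$ is generated by an exceptional collection. Hence $[\cO_\Delta]-[P]$ is a combination of exterior products, whose Chern characters lie in $H^{\mathrm{even}}\otimes H^{\mathrm{even}}$. It therefore suffices to extend $[P]$ to $K_0(\cX\times_R\cX)$.

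Take $\cB\subset\cT$ as in Definition~\ref{def:good}. Since $\Ku(X)$ is smooth and proper and $\cT_K$ is proper, the embedding $j\colon\Ku(X)\to\cT_K$ has a left adjoint $j^*$. Put $f=ij^*\colon\cT_K\to\Perf(X)$. The restriction of $f$ to $\cB_K$ has right adjoint $ji^!$. The functor
\[
f^{\op}\otimes f\colon \cB_K^{\op}\otimes\cB_K\longrightarrow \Perf(X)^{\op}\otimes\Perf(X)\simeq\Perf(X\times X)
\]
sends the kernel of $\RHom(a,-)\otimes b$ to the kernel of $\RHom(fa,-)\otimes fb$. Thus it acts on endofunctors by $\Phi\mapsto f\Phi ji^!$. As $fji^!\simeq ii^!$, it sends $\Delta_{\cB_K}$ to $P$.

By smoothness, $\Delta_\cB$ is an object of $\cB^{\op}\otimes_R\cB\subset\cT^{\op}\otimes_R\cT$. The decomposition of $\cT$ lets us write its class as $\sum_{a,b}[\Pi_{ab}]$, with $\Pi_{ab}\in\Perf(\cY_a)^{\op}\otimes_R\Perf(\cY_b)$.

The restriction of $f$ to $\Perf(\cY_{a,K})$ is given by a bounded coherent complex on $\cY_{a,K}\times X$. Indeed, for $Y$ proper, functors $\Perf(Y)\to\Db(X)$ correspond to objects of $\Db(Y\times X)$ by \cite{BNP17}. Extend this kernel to a bounded coherent complex on $\cY_a\times_R\cX$. We obtain an $R$-linear functor
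\[
f_a\colon\Perf(\cY_a)\longrightarrow\Db(\cX)=\Perf(\cX),
\]
where the equality uses the regularity of $\cX$. The class $\cP=\sum_{a,b}[(f_a^{\op}\otimes f_b)(\Pi_{ab})]$ lies in $K_0(\cX\times_R\cX)$ and restricts to $[P]$.
\end{proof}

\section{An integral Hodge-theoretic obstruction}\label{sec:hodge}

\subsection{Retractions}

Let $\cX$ be a semistable model of a smooth projective threefold $X$, with special fibre $Z$. From now on, integral homology is taken modulo torsion. Put $H=H_3(X_s,\Z)$. This lattice carries the limit mixed Hodge structure and the unimodular intersection form, which are compatible. Over a small disc $\cX$ retracts onto $Z$. The resulting map
\[
\spe\colon H\longrightarrow H_3(Z,\Z)
\]
is a morphism of mixed Hodge structures; see \cite[Chapter 11]{PS08}.

\begin{definition}
A \emph{retraction} for $\cX$ is a homomorphism $r\colon H_3(Z,\Z)\to H$ which is a morphism of mixed Hodge structures and satisfies $r\circ\spe=\id$.
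\end{definition}

\begin{proposition}\label{prop:Kretraction}
If some $\cP\in K_0(\cX\times_R\cX)$ extends the middle diagonal, then $\cX$ has a retraction.
\end{proposition}

\begin{proof}
Define a bilinear form on $H_3(Z,\Q)$ by
\[
b(x,y)=\langle\ch_3(\cP|_{Z\times Z}),\,x\times y\rangle .
\]
The class $\cP|_{Z\times Z}$ is a difference of vector bundles. Each of them is pulled back from the product of a Grassmannian and a projective space. So its Chern character is a Hodge class, and $b$ is a morphism of mixed Hodge structures to $\Q(3)$.

Despite the denominators in $\ch_3$, the form $b$ is integral on $H_3(Z,\Z)$. Any two integral classes are represented by maps from closed oriented $3$-manifolds $M$ and $M'$ \cite{Tho54}. Such manifolds are parallelizable, and hence so is $M\times M'$. On a closed parallelizable manifold the Chern character of a complex vector bundle integrates to an integer \cite{AH59}.

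Over a small disc, the inclusions of $Z\times Z$ in the fibre square and in the Cartesian square of $\cX$ are homotopy equivalences. Hence $\ch_3(\cP_s)$ is the pullback of $\ch_3(\cP|_{Z\times Z})$ by the product of the two specialization maps. For a fixed sign $\epsilon$ this gives
\[
b(\spe\, x,\spe\, y)=\epsilon\, x\cdot y\qquad (x,y\in H).
\]
Since $H$ is unimodular, the rule $r(x)\cdot y=\epsilon\, b(x,\spe\, y)$ defines a map $r\colon H_3(Z,\Z)\to H$. It is a retraction.
\end{proof}

Algebraic cycles give retractions too. A cycle $\Gamma$ on $X\times Y$ induces a map $\Gamma_*\colon H\to H^*(Y_s,\Z)\cong H_*(Y_s,\Z)$ by slant product.

\begin{lemma}\label{lem:cycles}
Let $\cY$ be smooth and projective over $R$, possibly disconnected, with generic fibre $Y$. Suppose that $\varphi\circ\Gamma_*=\id_H$, where $\Gamma$ is a cycle on $X\times Y$ and $\varphi\colon H^*(Y_s,\Z)\to H$ is a morphism of variations of Hodge structure after the appropriate Tate twists. Then $\cX$ has a retraction.
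\end{lemma}

\begin{proof}
The scheme $\cX\times_R\cY$ is regular, so the closure of $\Gamma$ has an integral cohomology class. Its restriction to $Z\times\cY_o$ is a Hodge class. This gives a map $H_3(Z,\Z)\to H^*(\cY_o,\Z)=H^*(Y_s,\Z)$ whose composite with $\spe$ is $\Gamma_*$. Compose it with the limit of $\varphi$.
\end{proof}

\begin{proposition}\label{prop:cycles}
Suppose that $X$ is rationally connected and $J=J(X)$ has potentially good reduction. Assume that one of the following holds over $\overline K$:
\begin{enumerate}
\item $X$ has a universal codimension two cycle;
\item $X$ is stably birational to a smooth projective variety $Y$ with potentially good reduction.
\end{enumerate}
Then over all sufficiently large extensions, every semistable model of $X$ has a retraction.
\end{proposition}

\begin{proof}
We extend $R$ freely, so that $J$ and $Y$ have smooth projective models and all cycles below are defined over $K$.

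(1) For a universal cycle $\Gamma$, the map $\Gamma_*\colon H\to H^1(J_s,\Z)$ is an isomorphism. Apply Lemma~\ref{lem:cycles} with $\varphi=\Gamma_*^{-1}$.

(2) There are correspondences $f$ from $X$ to $Y$ and $g$ from $Y$ to $X$ such that $g\circ f$ is the identity on $\CH_0(X_F)$ for every field $F\supset K$. This is the stable birational invariance of $\CH_0$; see \cite[Example 16.1.11]{Ful98}. Apply it to the generic point, as in \cite{BS83}. We find that $\Delta_X-g\circ f$ is equivalent to a cycle none of whose components dominates the first factor. After resolving the image of each component we get
\[
\Delta_X=g\circ f+\sum_k(e_k\times\id)_*\Theta_k ,
\]
where $e_k\colon S_k\to X$ is a morphism from a smooth projective variety of dimension at most two, and $\Theta_k$ is a $3$-cycle on $S_k\times X$.

The $k$-th term acts on $H$ through the homology of $S_k$ in degree $2\dim S_k-3$. So it acts trivially unless $S_k$ is a surface. In that case let $a_k\colon S_k\to J$ be the Abel--Jacobi map of $\Theta_k$. The map induced by $\Theta_k$ from $H_1(S_{k,s},\Z)$ to $H=H_1(J_s,\Z)$ is $(a_k)_*$. Thus the $k$-th term acts as the cycle $(e_k,a_k)_*[S_k]$ on $X\times J$, followed by the identification $H_1(J_s,\Z)=H$. Lemma~\ref{lem:cycles} now applies to $Y\sqcup J$.
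\end{proof}

\subsection{Degenerations along a curve of nodes}

Let $X_0$ be a projective threefold which is smooth outside a smooth connected curve $C$. Suppose that near each point of $C$ it is analytically isomorphic to $\{x_1x_2=x_3^2\}\times\C$. Then $N=(I_C/I_C^2)^\vee$ has rank three. The normal cone of $C$ is cut out by a nondegenerate quadratic form $q\colon N\to\cL$, where $\cL=\mathcal{E}xt^1(\Omega_{X_0},\cO_{X_0})$ is a line bundle on $C$. A flat deformation of $X_0$ over $R$ has a Kodaira--Spencer section $h\in H^0(C,\cL)$.

\begin{definition}\label{def:nodal}
A flat projective $R$-scheme $\cW$ is a \emph{degeneration along a curve of nodes} if its special fibre $X_0$ is as above, and $h$ has at least one zero and only simple zeros.
\end{definition}

By the Morse lemma with parameters, $\cW$ is given near a point of $C$ by
\begin{equation}\label{eq:local}
x_1x_2-x_3^2=t\,h,\qquad h=1\ \text{ or }\ h=z,
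\end{equation}
in analytic coordinates $(x_1,x_2,x_3,z,t)$. In particular the generic fibre $X$ is smooth. Put
\[
T=\{q=hv^2\}\subset\PP_C(N\oplus\cO_C),\qquad D=T\cap\{v=0\}.
\]
The threefold $T$ is smooth and fibred in quadric surfaces over $C$, with cones over the zeros of $h$. The surface $D$ is a smooth conic bundle over $C$. The rulings of the quadrics form a smooth connected double cover $\pi\colon C'\to C$, branched at the zeros of $h$. We write $\iota$ for its involution, and put
\[
I=H^1(C,\Q)(-1),\qquad I'=H^1(C',\Q)^{\iota=-1}(-1).
\]
The Leray spectral sequence of $T\to C$ gives $H^3(T,\Q)\cong H^1(C',\Q)(-1)=I\oplus I'$.

\begin{lemma}\label{lem:model}
After an extension of ramification index $2m$, the threefold $X$ has a semistable model $\cX$ whose special fibre is a chain $Z=Z_0\cup\dots\cup Z_m$. Here $Z_0=\Bl_CX_0$ and $Z_m=T$. Each $D_i=Z_{i-1}\cap Z_i$ is isomorphic to $D$, and $D_m=D\subset T$. For $0<i<m$, the component $Z_i$ is a $\PP^1$-bundle over $D$ with disjoint sections $D_i$ and $D_{i+1}$.
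\end{lemma}

\begin{proof}
In a suitable local parameter $t=s^{2m}$, so the local equation is $q(x)=s^{2m}h$. Blow up the reduced curve $C=\{x=s=0\}$. In the chart $s=x_is'$, $x_j=x_ix_j'$, the equation becomes $q(x')=x_i^{2m-2}s'^{2m}h$ with $x_i'=1$. The conic $q=0$ is smooth. So along $s'=0$ the total space is smooth and the fibre $x_is'=0$ has normal crossings.

In the chart $x=sx'$ the equation becomes $q(x')=s^{2m-2}h$. If $m=1$, this chart is smooth over the base. If $m>1$, it has the original form with $m-1$ in place of $m$. The exceptional divisor is then the fibrewise cone over $D$, and we repeat the construction along its curve of vertices. After $m$ steps the last exceptional divisor has affine coordinates $x/s^m$ and equation $q=h$. Different local choices of $x$ are related linearly modulo $t$ and $I_C^2$, so these coordinates identify the divisor with $T$.
\end{proof}

\begin{lemma}\label{lem:limit}
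For the model of Lemma~\ref{lem:model}, the monodromy on $H$ is trivial. The limit Hodge structure on $H^3(X_s,\Q)$ is pure and isomorphic to $H^3(X_0,\Q)\oplus I'$.
\end{lemma}

\begin{proof}
We use rational coefficients. For $1\le i\le m$ the restriction $H^*(Z_i)\to H^*(D_i)$ is surjective. For $i<m$ this holds because $D_i$ is a section. For $i=m$ it holds because $H^*(D)$ is generated by $H^*(C)$ and the relative hyperplane class. Hence the maps $\bigoplus H^k(Z_i)\to\bigoplus H^k(D_i)$ in Steenbrink's weight spectral sequence \cite[Chapter 11]{PS08} are surjective, and the dual Gysin maps are injective. It follows that the limit structure on $H^3$ is pure, so the unipotent monodromy is trivial. Moreover, this structure is the middle cohomology of
\[
\bigoplus_{i=1}^m H^1(D_i)(-1)\hookrightarrow\bigoplus_{i=0}^m H^3(Z_i)\twoheadrightarrow\bigoplus_{i=1}^m H^3(D_i).
\]
Both outer terms are isomorphic to $I^m$. The decomposition theorem for the semismall map $Z_0\to X_0$ gives $H^3(Z_0)\cong H^3(X_0)\oplus I$. Also $H^3(Z_i)\cong I^2$ for $0<i<m$, and $H^3(Z_m)\cong I\oplus I'$. So the middle term is $H^3(X_0)\oplus I'\oplus I^{2m}$. We conclude by the semisimplicity of polarizable Hodge structures.
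\end{proof}

\subsection{The obstruction}

\begin{definition}
A degeneration along a curve of nodes is \emph{essential} if $C$ has positive genus and the Hodge structures $I$ and $H^3(X_0,\Q)\oplus I'$ have no common simple factor.
\end{definition}

\begin{theorem}\label{thm:obstruction}
For an essential degeneration, none of the models of Lemma~\ref{lem:model} has a retraction.
\end{theorem}

\begin{proof}
The lines in the fibres of $T\to C$ form a $\PP^1$-bundle over $C'$. Choose a section of it. Sending a loop in $C'$ to the union of the corresponding lines gives a map
\[
c\colon H_1(C',\Z)\longrightarrow H_3(T,\Z),
\]
which is a morphism of Hodge structures up to a Tate twist. Two lines on a smooth quadric have intersection number $0$ if they belong to the same ruling, and $1$ otherwise. Represent $\alpha$ and $\beta$ by loops whose images in $C$ are transverse and avoid the branch points. Summing over the crossings gives
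\begin{equation}\label{eq:intersection}
c(\alpha)\cdot c(\beta)=\pm\,\alpha\cdot\iota\beta ,
\end{equation}
with a fixed sign. Each line meets $D$ once, so the intersection of $c(\alpha)$ with $D$ is $\pi_*\alpha\in H_1(C)=H_1(D)$.

Write $\alpha^{\pm}=\frac12(\alpha\pm\iota\alpha)$. Since $\pi_*\alpha^-=0$, the exact sequence
\[
H_3(T\setminus D,\Q)\longrightarrow H_3(T,\Q)\longrightarrow H_1(D,\Q)
\]
shows that $c(\alpha^-)$ comes from $T\setminus D$. The family is a submersion along $T\setminus D$. So a flow carries any relatively compact open subset of $T\setminus D$ onto an open subset of $X_s$, preserving orientations. In this way we obtain classes $v(\alpha)\in H\otimes\Q$ such that
\begin{equation}\label{eq:lift}
\spe\, v(\alpha)=c(\alpha^-)\ \text{ in } H_3(Z,\Q),\qquad v(\alpha)\cdot v(\beta)=\mp\,\alpha^-\cdot\beta^- .
\end{equation}
The second equality follows from \eqref{eq:intersection}.

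Suppose that $r$ is a retraction, and regard $c$ as a map to $H_3(Z,\Z)$. By Lemma~\ref{lem:limit} and essentiality, $r\circ c$ vanishes on the $\iota$-invariant part of $H_1(C',\Q)$. For $\alpha\in H_1(C',\Z)$ we therefore have
\[
r\,c(\alpha)=r\,c(\alpha^-)=r\,\spe\, v(\alpha)=v(\alpha).
\]
So $v(\alpha)$ lies in the lattice $H$. By \eqref{eq:lift}, the number $\alpha^-\cdot\beta^-$ is an integer for all $\alpha,\beta\in H_1(C',\Z)$.

On the other hand $\alpha^+=\frac12\pi^*\pi_*\alpha$, and hence
\[
\alpha^-\cdot\beta^-=\alpha\cdot\beta-\alpha^+\cdot\beta^+=\alpha\cdot\beta-\tfrac12\,\pi_*\alpha\cdot\pi_*\beta .
\]
The double cover $\pi$ is ramified, so $\pi_*$ is surjective on integral homology. Since $C$ has positive genus, we can choose $\alpha$ and $\beta$ with $\pi_*\alpha\cdot\pi_*\beta=1$. This is a contradiction.
\end{proof}

\begin{corollary}\label{cor:essential}
Let $X$ be the generic fibre of an essential degeneration.
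\begin{enumerate}
\item No Kuznetsov component of $X$, over any extension, has potentially good reduction.
\item Suppose that $X$ is rationally connected. Then $J(X)$ has good reduction after a ramified quadratic extension. Over $\overline K$, the threefold $X$ has no universal codimension two cycle, and is not stably birational to a smooth projective variety with potentially good reduction.
\end{enumerate}
\end{corollary}

\begin{proof}
The assertion about $J(X)$ follows from Lemma~\ref{lem:limit} and the N\'eron--Ogg--Shafarevich criterion for abelian varieties. Each of the properties to be excluded persists under further extension. We may therefore assume that the ramification index is even, and use the model of Lemma~\ref{lem:model}. Propositions~\ref{prop:diagonal} and~\ref{prop:Kretraction} in case (1), and Proposition~\ref{prop:cycles} in case (2), would then give a retraction. This contradicts Theorem~\ref{thm:obstruction}.
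\end{proof}

\section{Degenerations of Fano threefolds}\label{sec:fano}

We now produce an essential degeneration in each of the families \eqref{eq:list}. Ten of them contain double covers of smooth threefolds, and there we let the branch surface break into two pieces.

\subsection{Double covers}

\begin{lemma}\label{lem:lefschetz}
Let $V$ be a smooth projective variety of odd dimension $n$. Let $\lambda\colon V\to\PP^1$ have nondegenerate critical points with distinct, finite critical values. For a regular value $a\in\C$, let $V_a\to V$ be the double cover obtained by the base change $\mu^2=\lambda-a$. Fix a polarizable Hodge structure $E$. Then for very general $a$, the anti-invariant part $H^n(V_a,\Q)^-$ has no simple factor in common with $E$.
\end{lemma}

\begin{proof}
Join $a$ to the critical values $a_k$ by arcs meeting only at $a$. Up to homotopy, $V\setminus\lambda^{-1}(\infty)$ is obtained from the fibre $\lambda^{-1}(a)$ by attaching one thimble for each arc. Its preimage in $V_a$ is obtained from the same fibre by attaching two copies of each thimble. These two copies form a sphere $\Sigma_k$. The involution fixes the fibres over $a$ and $\infty$ pointwise, so the spheres $\Sigma_k$ span $H_n(V_a,\Q)^-$.

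When $a$ moves along the $k$-th arc to $a_k$, the variety $V_a$ acquires an ordinary double point with vanishing sphere $\Sigma_k$. Since $n$ is odd, the monodromy around $a_k$ is the transvection in $\Sigma_k$. A class with finite monodromy orbit is therefore orthogonal to every $\Sigma_k$. If it is anti-invariant, it is zero.

Finally, at a very general $a$, every Hodge class in $\Hom(E,H^n(V_a,\Q)^-)$ remains Hodge under all parallel transports. The integral Hodge classes form a definite lattice preserved by the monodromy, so they have finite orbits. The image of such a morphism consists of classes with finite orbit, and so it vanishes.
\end{proof}

\begin{proposition}\label{prop:double}
Let $L$ be a very ample line bundle on a smooth projective threefold $Y$, and let $C$ be the base curve of a Lefschetz pencil in $|L|$. Suppose that $C$ has positive genus and that $H^1(C,\Q)(-1)$ and $H^3(Y,\Q)$ have no common simple factor. Then there are a basis $f_1,f_2$ of the pencil and sections $h_1,h_2\in H^0(Y,L)$ such that the family of double covers
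\[
w^2=f_1f_2+t\,h_1h_2
\]
is an essential degeneration along $C$.
\end{proposition}

\begin{proof}
Take $f_1,f_2$ very general in the given pencil. Take $h_1,h_2$ very general in a pencil which restricts to a Lefschetz pencil on $C$. The special fibre $X_0=\{w^2=f_1f_2\}$ has a curve of nodes along $C$ and is smooth elsewhere. The Kodaira--Spencer section is $h_1h_2|_C$, which has simple zeros and positive degree.

The bundle $T$ has equation $w^2=f_1f_2+h_1h_2v^2$. Its section by $f_1=0$ consists of one line from each ruling, so $C'$ is the curve $w^2=h_1h_2$ over $C$. Lemma~\ref{lem:lefschetz}, applied to $V=C$, shows that $I'$ has no simple factor in common with $I$.

Now let $V=\Bl_CY$. The blow-up $\Bl_CX_0$ is the double cover $V_a$ of $V$ given by $\mu=w/f_2$. The invariant part of its third cohomology is $H^3(V,\Q)=H^3(Y,\Q)\oplus I$. Hence
\[
H^3(X_0,\Q)\cong H^3(Y,\Q)\oplus H^3(V_a,\Q)^- .
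\]
By the hypothesis and Lemma~\ref{lem:lefschetz}, this has no simple factor in common with $I$.
\end{proof}

\begin{corollary}\label{cor:ten}
Each family in the following table contains the generic fibre of an essential degeneration.
\[
\renewcommand{\arraystretch}{1.15}
\begin{array}{c|l|c|c}
\text{family} & Y & L & g(C)\\ \hline
Y_2 & \PP^3 & \cO(2) & 1\\
X_2 & \PP^3 & \cO(3) & 10\\
X_4 & \text{quadric threefold} & \cO(2) & 5\\
X_6 & \text{cubic threefold} & \cO(1) & 1\\
X_8 & \text{intersection of two quadrics in }\PP^5 & \cO(1) & 1\\
X_{10} & \text{quintic del Pezzo threefold} & \cO(1) & 1\\
\text{2-2} & \PP^1\times\PP^2 & \cO(1,2) & 3\\
\text{2-6} & \text{divisor of bidegree }(1,1)\text{ in }\PP^2\times\PP^2 & \cO(1,1) & 1\\
\text{2-8} & \text{blow-up of }\PP^3\text{ at a point} & -\frac12K_Y & 1\\
\text{3-1} & \PP^1\times\PP^1\times\PP^1 & \cO(1,1,1) & 1
\end{array}
\]
\end{corollary}

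\begin{proof}
A smooth double cover of $Y$ branched in $|2L|$ belongs to the stated family \cite{IP99}. The genus is given by $2g(C)-2=(K_Y+2L)L^2$. We have $H^3(Y,\Q)=0$ except in the rows $X_6$ and $X_8$. In those two rows $C$ is elliptic. Its $j$-invariant varies, since $C$ specializes to a nodal curve in a Lefschetz pencil on a hyperplane section of $Y$. So a very general $C$ is not isogenous to a factor of $J(Y)$. Proposition~\ref{prop:double} applies in every row.
\end{proof}

\subsection{The cases of \texorpdfstring{$Y_1$}{Y1}, 2-1 and 2-3}

\begin{proposition}\label{prop:Y1}
Let $g(x_0,x_1,x_2)$ be a very general quartic form. There are cubic forms $h_1,h_2$ such that
\[
\{w^2=y(y^2+g)+t\,h_1h_2\}\subset\PP(1,1,1,2,3)
\]
is an essential degeneration with generic fibre in the family $Y_1$.
\end{proposition}

\begin{proof}
The special fibre $X_0$ is smooth except for a curve of nodes along the plane quartic $C=\{w=y=g=0\}$. Choose $h_1,h_2$ as in the proof of Proposition~\ref{prop:double}. Then we have a degeneration along a curve of nodes, and $I'$ has no simple factor in common with $I$. It remains to examine $H^3(X_0,\Q)$.

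Blowing up the smooth point $x=0$ of $X_0$ does not change $H^3$. It gives an elliptic fibration over $\PP^2$ with cuspidal fibres over $C$. All other fibres are isomorphic to the curve $E\colon w^2=y^3+y$. Let $S=\{u^4=g\}\subset\PP^3$. Over $\PP^2\setminus C$ the fibration coincides with $(S\times E)/\mu_4$, where $\mu_4$ acts on $H^1(E,\C)$ by its two primitive characters. The Leray spectral sequence, which respects Hodge structures \cite{Ara05}, shows that $H^3(X_0,\Q)$ is a subquotient of
\[
A=\bigl(H^2(S,\Q)\otimes H^1(E,\Q)\bigr)^{\mu_4}.
\]
The surface $S$ is K3 and $S/\mu_2$ is a del Pezzo surface of degree two. So the two primitive eigenspaces of $H^2(S,\C)$ have Hodge numbers $(1,6,0)$ and $(0,6,1)$. The field $\Q(i)$ acts on $A$ through $E$. Each of its two eigenspaces in $A\otimes\C$ has exactly two nonzero Hodge numbers, namely $1$ and $6$.

Since $C$ is very general, $I$ is simple with endomorphism algebra $\Q$. The $I$-isotypic part of $A$ is thus $I\otimes\Q(i)^k$ for some $k$. Each of its eigenspaces has Hodge numbers $(3k,3k)$. This forces $k=0$.
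\end{proof}

\begin{corollary}\label{cor:blowups}
The families \textup{2-1} and \textup{2-3} contain generic fibres of essential degenerations.
\end{corollary}

\begin{proof}
These families consist of blow-ups of $Y_1$ and $Y_2$ along a smooth elliptic curve cut out by two half-anticanonical divisors. In the degenerations already constructed, blow up the family of curves $E_t$ lying over a very general point of $\PP^2$, respectively a very general line of $\PP^3$. The curve $E_0$ is smooth and disjoint from $C$. The only change is that $H^1(E_0,\Q)(-1)$ is added to $H^3(X_0,\Q)$. In the first case $I$ is simple of rank six. In the second case the $j$-invariant of $E_0$ varies with the line, so $E_0$ is not isogenous to $C$. In both cases the degeneration remains essential.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{theorem}\label{thm:fano}
Each family in \eqref{eq:list} has a member $X$ over some $K$ such that $J(X)$ has good reduction, no Kuznetsov component of $X$ has potentially good reduction, and $X_{\overline K}$ is not stably birational to a smooth projective variety with potentially good reduction.
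\end{theorem}

\begin{proof}
Corollary~\ref{cor:ten}, Proposition~\ref{prop:Y1} and Corollary~\ref{cor:blowups} give an essential degeneration in each family. Make a ramified quadratic extension and apply Corollary~\ref{cor:essential}.
\end{proof}

\begin{remark}
Being essential depends only on the family modulo $t^2$, so the theorem is not confined to double covers. For instance, the examples in the row $X_{10}$ are sections of the cone over $\mathrm{Gr}(2,5)$ by a quadric and three hyperplanes through the vertex. Adding $t^2w$ to the equation of one hyperplane gives an essential degeneration of ordinary Gushel--Mukai threefolds.
\end{remark}

\begin{remark}
In example \eqref{eq:example}, the threefold $\Bl_CX_0$ is a quadric surface bundle over $\PP^1$, so $X_0$ is rational. Also, Corollary~\ref{cor:essential}(1) does not use the Fano condition. For $Y=\PP^3$ and $L=\cO(4)$ it gives a degeneration of Calabi--Yau threefolds with finite monodromy whose derived category does not have potentially good reduction.
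\end{remark}

\begin{theorem}\label{thm:general}
Let $X$ be a very general complex member of a family in \eqref{eq:list}.
\begin{enumerate}
\item The category $\Ku(X)$ does not embed fully faithfully in a proper category $\cT=\langle\Db(A_1),\dots,\Db(A_l)\rangle$, where each $A_i$ is a point or is isogenous to a power of $J(X)$.
\item The threefold $X$ has no universal codimension two cycle.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Suppose that a member $X$ has such an embedding, and put $A=\bigsqcup A_i$. The projection of $\Db(X)$ onto $\Ku(X)$ factors through $\cT$, and the identity of $\cT$ is filtered by the projections to its components. The functors involved have Fourier--Mukai kernels \cite{Toe07}. Therefore $X$ has the following property:
\begin{itemize}
\item[$(*)$] for some such $A$, there are $U\in K_0(X\times A)$ and $V\in K_0(A\times X)$ such that $\ch_3(V\circ U)$ and the diagonal have the same component in $H^3(X,\Q)\otimes H^3(X,\Q)$.
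\end{itemize}
Deformations of Fano manifolds are unobstructed. So all members of the family are parametrized by an irreducible variety $M$, an open subset of a Hilbert scheme. Each $A_i$ is a quotient of a power of $J(X)$ by a finite subgroup. The choices of $A$ are thus parametrized by countably many finite \'etale covers of $M$. The classes $U$ and $V$ are differences of coherent sheaves, which are parametrized by countably many relative Quot schemes. These are projective over $M$, and the condition on $\ch_3$ is locally constant on them. Hence the locus where $(*)$ holds is a countable union of closed subsets of $M$. It suffices to show that this locus is not all of $M$.

If it were, $(*)$ would hold on all the smooth fibres of an essential degeneration in the family. One of the parameter spaces above would then dominate the base curve. So $(*)$ would hold for the generic fibre after an extension. We may assume that the ramification index is even. Then $A$ has a smooth projective model $\mathcal{A}$, because $J(X)$ has good reduction. Let $\cX$ be the model of Lemma~\ref{lem:model}. The classes $U$ and $V$ extend to the regular scheme $\cX\times_R\mathcal{A}$. As $\mathcal{A}$ is smooth and proper over $R$, their convolution lies in $K_0(\cX\times_R\cX)$, and it extends the middle diagonal. Proposition~\ref{prop:Kretraction} now contradicts Theorem~\ref{thm:obstruction}.

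(2) A cycle on $J(X)\times X$ is universal exactly when its class induces the canonical isomorphism $H_1(J(X),\Z)\to H_3(X,\Z)$. So the same argument applies, with relative Chow varieties in place of Quot schemes. If a very general member had a universal cycle, then so would the geometric generic fibre of an essential degeneration. This contradicts Corollary~\ref{cor:essential}(2).
\end{proof}

\end{document}
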